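\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pin}{\varphi^{\mathrm{in}}}
\newcommand{\pout}{\varphi^{\mathrm{out}}}

\title{Characterizing Stable Gapped Spin Systems\\ by Their Superselection Sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
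\maketitle

\begin{abstract}
We ask when the spectral gap of a translation-invariant quantum spin Hamiltonian on $\Z^d$ survives all weak extensive perturbations. The dimension is arbitrary, the Hamiltonian may be frustrated and far from any solvable model, and nothing is assumed about its finite-volume spectra. If the ground state is short-range entangled, we prove that the gap is stable if and only if every positive-energy representation is a multiple of the vacuum representation. All nearby Hamiltonians then have a unique, gapped ground state. In the toric code phase, the gap is stable if and only if there are no positive-energy sectors besides the four anyon sectors. Both results rest on an alternative that holds for a larger class of ground states: either the gap is stable, or the Hamiltonian has a translation-invariant ensemble of defects with zero energy.

\medskip\noindent
Mathematics Subject Classification: 82B10, 81Q15, 46L60.

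\noindent
Keywords and Phrases: Quantum spin systems, Spectral gap, Spectral flow, Superselection sectors, Invertible states.
\end{abstract}

\section{Introduction}

In the theory of quantum matter, a gapped phase is pictured as an open set of Hamiltonians whose ground states are separated by a gap from all excitations. This picture presupposes that the gap is \emph{stable}, meaning that it survives every perturbation which is weak per lattice site. Such a perturbation is unbounded in infinite volume, and there are gapped Hamiltonians that are not stable. Establishing openness of the set of Hamiltonians with a unique gapped ground state is a long-standing goal, see \cite[Section 6]{N}. In dimension $d\geq2$, the available theorems start from a Hamiltonian of special form: classical, non-interacting or frustration-free.

In this paper we give a necessary and sufficient condition for stability. It applies to every translation-invariant Hamiltonian with rapidly decaying interactions whose ground state is gapped and short-range entangled. The condition is that the Hamiltonian has no superselection sector of positive energy other than the vacuum sector. It is purely qualitative: it involves no local gap and no rate at which boundary effects decay. We prove the corresponding characterization in the topologically ordered phase of the toric code as well.

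The proof has two stages.
\begin{itemize}
\item[(a)] A non-autonomous unitary flow makes the perturbed Hamiltonian block diagonal with respect to the unperturbed ground state. This reduces stability to an operator inequality $H\geq cK$, where $K$ counts defects.
\item[(b)] If that inequality fails, there are states whose energy per defect tends to zero. Their defects may be so dilute that the states converge to the vacuum. We therefore normalize them per defect and obtain in the limit a \emph{weight} instead of a state. Its GNS representation has positive energy, and we show that it contains a new sector.
\end{itemize}
Stage (a) follows the strategy of Bravyi, Hastings and Michalakis \cite{BHM}. Stage (b), together with its converse, is the new part.

Section \ref{sec:results} states the results and compares them with earlier work. Section \ref{sec:method} divides the argument into four theorems and deduces the main results from them. Section \ref{sec:examples} treats two explicit families, in one of which the obstruction does occur. The four theorems are proven in Sections \ref{sec:vacuum}--\ref{sec:sectors}. Section \ref{sec:app} is an appendix on locality estimates and on the reference models.

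\section{Stability of Gapped Spin Hamiltonians}\label{sec:results}

\subsection{Gapped Spin Hamiltonians}

Let $\fA$ be the quasi-local $C^*$-algebra of a spin system on $\Z^d$, with the same finite-dimensional spin at each site, and let $\tau_x$ be the translations. We write $|x|$ for the maximum norm, $Q_r(x)$ for the cube of radius $r$ about $x$, and $Q_r:=Q_r(0)$. If $\E_{r,x}$ is the tracial conditional expectation onto the observables in $Q_r(x)$, set
\[
\|A\|_{p,x}:=\|A\|+\sup_{r\in\mathbb N_0}(1+r)^p\|A-\E_{r,x}A\|,\qquad \|A\|_p:=\|A\|_{p,0}.
\]
The observables for which all these norms are finite form the Fr\'echet algebra $\cA$ of \emph{almost local} observables. An \emph{interaction} is a family $V=(V_x)_{x\in\Z^d}$ of self-adjoint observables with
\[
\tn{V}_p:=\sup_x\|V_x\|_{p,x}<\infty\qquad\text{for all }p.
\]
Interactions form a Fr\'echet space $\cV$, which contains all bounded finite-range ones. Each $V\in\cV$ generates a dynamics $\alpha^V_t$ with derivation $i[V,A]:=i\sum_x[V_x,A]$. An automorphism is \emph{locally generated} if it is the finite-time evolution of a time-dependent interaction, see Section \ref{sec:locality}.

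A state $\varphi$ is a \emph{ground state} of $V$ if $\varphi(A^*[V,A])\geq0$ for all $A\in\cA$. It has \emph{gap} at least $\gamma>0$ if
\begin{equation}\label{gap}
\varphi(A^*[V,A])\geq\gamma\big(\varphi(A^*A)-|\varphi(A)|^2\big),\qquad A\in\cA .
\end{equation}
A \emph{positive-energy representation} of $V$ is a unital representation $\pi$ of $\fA$ together with a self-adjoint operator $L\geq0$ such that
\[
\pi(\alpha_t^V(A))=e^{itL}\pi(A)e^{-itL}.
\]
The operator $L$ need not have any eigenvector.

Throughout, $H=(\tau_xh^0)_x$ is a translation-invariant interaction and $\alpha_t:=\alpha_t^H$. Our basic condition is the following.
\begin{itemize}
\item[A1:] $\omega$ is a translation-invariant ground state of $H$ with gap at least $\gamma>0$.
\end{itemize}
Then $\omega$ is pure, by \cite[Proposition 5.3.19]{BR}. Its GNS representation on $\cH$, with cyclic vector $\Omega$, is called the \emph{vacuum representation}. We identify $\fA$ with its image and also write $H$ for the GNS Hamiltonian. Thus $H\Omega=0$ and $H\geq\gamma$ on $\Omega^\perp$. Define
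\[
\cJ:=\{b\in\cA: b\Omega=0\},\qquad \cB:=\cJ\cap\cJ^*,\qquad F(x):=(1+|x|)^{-d-1}.
\]
Positive elements of $\cB$ are detectors which do not respond to the vacuum. Two further conditions will appear.
\begin{itemize}
\item[A2:] There are $p_0$ and $0\leq k\in\cB$ such that, with $k_x:=\tau_xk$,
\[
b^*b\leq\|b\|_{p_0}^2\sum_xF(x)k_x\qquad\text{for all }b\in\cJ .
\]
\item[A3:] Every positive-energy representation of $H$ is a multiple of the vacuum representation.
\end{itemize}
Condition A2 says that the translates of one detector control all others. It concerns the state alone, and it holds in the following two cases.

The state $\omega$ is \emph{invertible}, or short-range entangled \cite{KSY}, if
\begin{equation}\label{inv}
(\omega\otimes\omega')\circ\sigma=\omega_0
\end{equation}
for a pure state $\omega'$ of a second spin system on $\Z^d$, a locally generated automorphism $\sigma$ of the combined system, and a pure product state $\omega_0$. None of $\omega'$, $\sigma$, $\omega_0$ has to be translation invariant.

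For $d=2$ and two qubits per site, $\omega$ is \emph{in the toric code phase} if $\omega\circ\sigma$ is the zero-energy state $\omega_0$ of Kitaev's toric code \cite{K03}, for a locally generated $\sigma$ commuting with translations. The four \emph{anyon representations}, one of which is the vacuum representation, are those of the toric code transported by $\sigma$. See Section \ref{sec:toric}.

\begin{proposition}[States satisfying A2]\label{prop:A2}
A translation-invariant state satisfies A2 if it is invertible or in the toric code phase. So does the zero-energy state of a translation-invariant frustration-free model with polynomial local gaps and local topological order, in the sense of \eqref{LG}--\eqref{LTQO}.
\end{proposition}

\subsection{Main Results}

We call $H$ \emph{stable} if there is a neighborhood $\cU$ of $0$ in $\cV$ with the following property. For every $V\in\cU$ with finitely many non-zero terms, the operator $H+\sum_xV_x$ on $\cH$ has a simple lowest eigenvalue, at distance at least $\gamma/2$ from the rest of its spectrum. The point is that $\cU$ does not depend on the number of terms. Perturbations are never required to be translation invariant.

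\begin{theorem}[Stability of short-range entangled ground states]\label{thm:inv}
Assume A1 and let $\omega$ be invertible. The following are equivalent:
\begin{itemize}
\item[(i)] $H$ is stable.
\item[(ii)] Condition A3 holds.
\item[(iii)] For all $V$ in a neighborhood of $0$ in $\cV$, the interaction $H+V$ has exactly one ground state, and this state is gapped.
\end{itemize}
If they hold and $\varepsilon\in(0,1)$, then for all sufficiently small $V$ the ground state of $H+V$ is $\omega\circ\beta$ with $\beta$ locally generated. Its gap is at least $(1-\varepsilon)\gamma$, and every positive-energy representation of $H+V$ is a multiple of its GNS representation.
\end{theorem}

Among translation-invariant Hamiltonians with an invertible gapped ground state, this identifies the interior points of the set of Hamiltonians with a unique gapped ground state. Note that A3 asks for more than uniqueness of the ground state, since it also concerns representations without a lowest-energy vector.

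\begin{theorem}[Stability in the toric code phase]\label{thm:toric}
Assume A1 and let $\omega$ be in the toric code phase. Then $H$ is stable if and only if each of its positive-energy representations is a direct sum of anyon representations.
\end{theorem}

To describe the mechanism behind both theorems, we first fix an energy density. For rapidly decaying $g$ put
\[
\alpha_g^V(A):=\int g(t)\alpha^V_t(A)\,dt,\qquad \hat g(\nu):=\int g(t)e^{it\nu}dt .
\]
Fix an even Schwartz function $\theta\geq0$ with $\int\theta=1$ and $\operatorname{supp}\hat\theta\subset(-\gamma/2,\gamma/2)$. As in \cite[Appendix D]{K06}, let
\[
h:=\alpha_\theta(h^0)-\omega(h^0),\qquad h_x:=\tau_xh .
\]
Since $\alpha_\theta(h^0)\Omega=\hat\theta(H)h^0\Omega=\omega(h^0)\Omega$, we have $h\in\cB$. Moreover
\begin{equation}\label{same}
\sum_x[h_x,A]=\int\theta(t)\,\alpha_t\big([H,\alpha_{-t}(A)]\big)\,dt=[H,A],\qquad A\in\cA .
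\end{equation}
Hence $H=\sum_xh_x$ on the core $\cA\Omega$.

A \emph{ground weight} is a positive linear functional $w$ on $\cB$ which is continuous in the topology of $\cA$, is invariant under all $\alpha_t$ and $\tau_x$, and satisfies
\[
w(b^*[H,b])\geq0\qquad\text{for all }b\in\cJ .
\]
It need not be bounded for the operator norm. Under A2 we call it \emph{tensionless} if $w(k)=1$ and $w(h)=0$. It then describes an ensemble of defects that cost no energy.

\begin{theorem}[The stability alternative]\label{thm:alt}
Assume A1--A2. If $H$ has no tensionless ground weight, then it is stable. In that case, given $\varepsilon\in(0,1)$, for all sufficiently small $V\in\cV$ the interaction $H+V$ has a ground state $\omega\circ\beta$ with gap at least $(1-\varepsilon)\gamma$ and $\beta$ locally generated. If $\omega$ is invertible or in the toric code phase, then conversely a stable $H$ has no tensionless ground weight.
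\end{theorem}

Along a path of Hamiltonians, A2 has to be checked only at the start.

\begin{corollary}[How a gapped path ends]\label{cor:path}
Assume A1--A2, let $V$ be a translation-invariant interaction, and let $\beta_s$ be the flow \eqref{flow}. Let $s_*$ be the supremum of all $s\geq0$ such that, for each $s'\in[0,s]$, the state $\omega\circ\beta_{s'}$ is a ground state of $H+s'V$ with gap at least $\gamma$. If $s_*<\infty$, then either the gap at $s_*$ has decreased to $\gamma$, or $H+s_*V$ has a tensionless ground weight relative to $\omega\circ\beta_{s_*}$.
\end{corollary}

\begin{remark}
We prove nothing about ground states that violate A2, and we do not prove that A1 and A3 imply A2. The implication from A3 to stability uses compactness and gives no explicit size for the neighborhood $\cU$.
\end{remark}

\subsection{Historical Overview}

Quantum perturbations of classical models satisfying a Peierls condition were treated in \cite{BKU,DFF}. Yarotsky proved uniqueness of the ground state for weak perturbations of independent spins \cite{Y05}, and stability under relatively bounded perturbations \cite{Y06}. A local block-diagonalization scheme for weakly coupled spins is developed in \cite{FP,DFPR}. Weak perturbations of gapped free fermions are covered by \cite{DS,H19}.

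Bravyi, Hastings and Michalakis \cite{BHM} proved stability for commuting projector models with local topological order. Michalakis and Zwolak \cite{MZ} extended this to frustration-free models with local gaps. The work closest to ours is that of Nachtergaele, Sims and Young \cite{NSY}, whose notion of stability in the GNS representation we have adopted. They assume a bulk gap, frustration-freeness, polynomial local gaps and local topological order, and they do not need translation invariance. For the frustration-free models of Proposition \ref{prop:A2}, $k$ is a multiple of $h^0$, so $w(k)=1$ forces $w(h)=w(h^0)>0$. Theorem \ref{thm:alt} thus recovers their conclusion for these models.

For a general gapped Hamiltonian, Yin and Lucas \cite{YL} showed that the ground state is robust for very long, but finite, times. Gap stability for spin chains is also the subject of the recent preprint \cite{chains}, which we do not use. We know of no earlier necessary and sufficient condition for stability in dimension $d\geq2$.

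Several tools are borrowed. The spectral flow is due to Hastings and Wen \cite{HW}, see also \cite{BMNS}. Weights obtained by summing detectors over all translations go back to the particle weights of Buchholz, Porrmann and Stein \cite{BPS}. Approximate units for the left kernel of a ground state, with control of their localization, were used by Moon and Ogata \cite{MO} and in \cite{BTW}. The units of Lemma \ref{lem:unit} have in addition a small energy transfer. The ground states of the toric code Hamiltonian itself were classified in \cite{CNN}.

\section{Spectral Flow and Ground Weights}\label{sec:method}

\subsection{Setup of the Spectral Flow}

For $V\in\cV$ write $\alpha^s:=\alpha^{H+sV}$. The odd function
\[
m(t):=-\operatorname{sgn}(t)\int_{|t|}^\infty\theta(t')\,dt'
\]
decays rapidly and satisfies $\hat m(0)=0$ and $\hat m(\nu)=1/(i\nu)$ for $|\nu|\geq\gamma/2$. The spectral flow is the solution of the non-autonomous equation
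\begin{equation}\label{flow}
\partial_s\beta_s(A)=\beta_s\big(i[G_s,A]\big),\qquad\beta_0=\mathrm{id},\qquad G_{s,x}:=\alpha^s_m(V_x).
\end{equation}
It exists for every $V$, whether or not the gap stays open.

Assume A2 and let $K_\Lambda:=\sum_{x\in\Lambda}k_x$. We call $H$ \emph{coercive} if, for some $c>0$,
\begin{equation}\label{coercive}
H\geq cK_\Lambda\quad\text{on }\cH\text{, for all finite }\Lambda\subset\Z^d .
\end{equation}

\begin{theorem}[Block diagonalization]\label{thm:flow}
Assume A1--A2. Then $H$ is stable if and only if it is coercive. Statement (iii) of Theorem \ref{thm:inv} also implies coercivity. If $H$ is coercive and $0<\varepsilon\leq1/4$, then for all $V$ in a neighborhood of $0$ there is an interaction $W$ with terms in $\cB$ such that
\begin{equation}\label{conj}
\beta_1\,\alpha^{H+V}_t\beta_1^{-1}=\alpha_t^{H+W},\qquad
\sum_x|\langle\psi,W_x\psi\rangle|\leq\varepsilon\langle\psi,H\psi\rangle\quad(\psi\in\cA\Omega).
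\end{equation}
In particular, $\omega\circ\beta_1$ is a ground state of $H+V$ with gap at least $(1-\varepsilon)\gamma$.
\end{theorem}

\subsection{From Coercivity to Sectors and Back}

\begin{theorem}[Existence of a tensionless weight]\label{thm:weight}
Assume A1--A2. If $H$ is not coercive, it has a tensionless ground weight.
\end{theorem}

\begin{theorem}[Exclusion of tensionless weights]\label{thm:liouville}
Assume A1.
\begin{itemize}
\item[(i)] Under A3, every ground weight is zero.
\item[(ii)] Let $\omega$ be in the toric code phase and suppose that all positive-energy representations are direct sums of anyon representations. Then every ground weight with $w(h)=0$ is zero.
\end{itemize}
\end{theorem}

\begin{theorem}[Sectors of coercive Hamiltonians]\label{thm:cut}
Assume A1.
\begin{itemize}
\item[(i)] Let $\omega$ be invertible. Let $H'=(h'_x)$ be an interaction with terms in $\cB$ such that $\sum_xh_x'\geq c\sum_xk_x$ as forms on $\cA\Omega$, for some $c>0$. Then every positive-energy representation of $H'$ is a multiple of the vacuum representation.
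\item[(ii)] If $\omega$ is in the toric code phase and $H$ is coercive, then every positive-energy representation of $H$ is a direct sum of anyon representations.
\end{itemize}
\end{theorem}

\subsection{Derivation of the Main Results}

The first two assertions of Theorem \ref{thm:alt} follow from Theorems \ref{thm:weight} and \ref{thm:flow}.

Let $\omega$ be invertible or in the toric code phase, so that A2 holds. Call \emph{sector condition} A3 in the first case and the condition of Theorem \ref{thm:toric} in the second. Theorems \ref{thm:cut}, \ref{thm:liouville} and \ref{thm:weight} give, in this order,
\[
\text{coercive}\ \Rightarrow\ \text{sector condition}\ \Rightarrow\ \text{no tensionless weight}\ \Rightarrow\ \text{coercive}.
\]
With Theorem \ref{thm:flow}, this proves Theorem \ref{thm:toric}, the converse in Theorem \ref{thm:alt}, and the implications (iii)$\Rightarrow$(i)$\Leftrightarrow$(ii) of Theorem \ref{thm:inv}.

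Now let $\omega$ be invertible and $H$ coercive, and take $W$ from \eqref{conj}. The interaction $H'=(h_x+W_x)$ generates $\alpha^{H+W}$ and satisfies the hypothesis of Theorem \ref{thm:cut}(i). The GNS representation of any ground state of $H'$ has positive energy, so it is a multiple of the vacuum representation. By Lemma \ref{lem:multiple} below, that ground state is $\omega$. Conjugating with $\beta_1$ gives (iii) and the last assertions of Theorem \ref{thm:inv}.

It remains to prove Corollary \ref{cor:path}. Inequality \eqref{gap} passes to the limit $s\to s_*$, so A1 holds at $s_*$. Since $\beta_{s_*}$ commutes with translations, A2 holds there too, with a multiple of $\beta_{s_*}^{-1}(k)$ as detector. Suppose that the gap at $s_*$ exceeds $\gamma$ and that there is no tensionless weight. Then $H+s_*V$ is coercive, and we apply \eqref{conj} to its perturbation $tV$, with the same $\theta$. The corresponding flow at time $1$ is $\beta_{s_*}^{-1}\beta_{s_*+t}$. For all small $t>0$, the state $\omega\circ\beta_{s_*+t}$ is therefore a ground state of $H+(s_*+t)V$ with gap at least $\gamma$. This contradicts the definition of $s_*$. \hfill$\Box$

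\section{Illustration of the Method}\label{sec:examples}

In this section there is one qubit per site, $n_x$ is the projection onto the spin-down state at $x$, and $\omega$ has all spins up. By Lemma \ref{lem:ref}, A2 holds with $k$ a multiple of $n_0$. We write $N:=\sum_xn_x$.

\subsection{Frustrated Magnets above Saturation}

Let $H_0$ be any translation-invariant finite-range interaction whose terms conserve $N$. Then $\Omega$ is an eigenvector of each term, and after subtracting a constant the terms lie in $\cB$. By \eqref{dom} below, $\pm H_0\leq CN$ on $\cA\Omega$. Hence the saturation field
\[
\mu_c:=\inf\{\mu: H_0+\mu N\geq0\text{ on }\cA\Omega\}
\]
is finite. For $\mu>\mu_c$ we have $H_0+\mu N\geq(\mu-\mu_c)N$, which gives A1 and coercivity. By Theorems \ref{thm:flow} and \ref{thm:inv}, all Hamiltonians close to $H_0+\mu N$ have a unique, gapped ground state. This holds for every $\mu>\mu_c$, however frustrated the couplings are. The perturbation may be disordered and need not conserve $N$.

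\subsection{A Tensionless String}

Let $d\geq2$, let $e_1$ be the first unit vector, and take $h^0=n_0(1-n_{e_1})$. On $\cH$, the Hamiltonian counts the maximal segments of down spins in direction $e_1$. So A1 holds with $\gamma=1$, and $h=h^0$ because the terms commute.

For $y\in\Z^{d-1}$ let $\varphi_y$ be the product state whose down spins fill the line $\Z\times\{y\}$. Each $\varphi_y$ vanishes on all $h_x\geq0$ and is therefore a ground state. Since $\sum_y\varphi_y(n_x)=1$ for every $x$, \eqref{dom} shows that
\[
w(X):=\sum_y\varphi_y(X),\qquad X\in\cB,
\]
converges and defines a ground weight. It has $w(n_0)=1$ and $w(h)=0$, so a multiple of it is tensionless. Correspondingly $H$ is unstable: for $H-\lambda N$, a segment of length $\ell$ has energy $1-\lambda\ell$. The gap is produced by the ends of a string, whereas stability requires a cost per unit length.

\section{Technical Proofs in the Vacuum Sector}\label{sec:vacuum}

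We assume A1--A2 and use the locality estimates (L1)--(L4) of Section \ref{sec:locality}. Constants $C$ may change from line to line. If $X=X^*\in\cB$, then $|X|^{1/2}\in\cJ$. Hence A2, translation invariance and \eqref{root} give, with $p_1:=4p_0$,
\begin{equation}\label{dom}
\pm X\leq C\|X\|_{p_1,y}\sum_xF(x-y)k_x\qquad\text{for all }y\in\Z^d .
\end{equation}
For $X\in\cB$ and $A\in\cA$ we have $\tau_x(X)A\Omega=[\tau_xX,A]\Omega$. So (L1) yields
\begin{equation}\label{finite}
\sum_x\|\tau_x(X)A\Omega\|\leq C\|X\|_{d+1}\|A\|_{d+1}.
\end{equation}

\subsection{Block Diagonalization}

Theorem \ref{thm:flow} is the combination of the next two lemmata.

\begin{lemma}[Necessity of coercivity]
If $H$ is stable, or if statement (iii) of Theorem \ref{thm:inv} holds, then $H$ is coercive.
\end{lemma}

\begin{proof}
Choose $\lambda_0>0$ so that the interactions $(-\lambda1_\Lambda(x)k_x)_x$ lie in the given neighborhood for all $0\leq\lambda\leq\lambda_0$ and all finite $\Lambda$. Fix $\Lambda$. The set of $\lambda\in[0,\lambda_0]$ with $H-\lambda K_\Lambda\geq0$ is an interval $[0,\lambda_1]$. The vector $\Omega$ is a ground state of $H-\lambda_1K_\Lambda$ with energy $0$. Under either hypothesis, this eigenvalue is simple and isolated. Since $K_\Lambda$ is bounded and annihilates $\Omega$, it follows that $H-\lambda_1K_\Lambda\geq\delta K_\Lambda$ for some $\delta>0$. Thus $\lambda_1=\lambda_0$, and \eqref{coercive} holds with $c=\lambda_0$.
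\end{proof}

\begin{lemma}[Sufficiency of coercivity]
If $H$ is coercive, then it is stable and \eqref{conj} holds for small $V$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$ define
\[
Y_{s,x}:=\beta_s\alpha^s_\theta(\tau_xh^0+sV_x)-\alpha_\theta(\tau_xh^0),\qquad W_{s,x}:=Y_{s,x}-\omega(Y_{s,x}).
\]
The computation \eqref{same}, applied to $H+sV$, gives
\begin{equation}\label{deriv}
[H+W_s,A]=\beta_s\big([H+sV,\beta_s^{-1}(A)]\big),\qquad A\in\cA .
\end{equation}
The algebra $\cA$ is dense and invariant under the dynamics involved, hence a core for their generators. Therefore $\beta_s\alpha^s_t\beta_s^{-1}=\alpha_t^{H+W_s}$.

By (L2)--(L3) there is $q$ such that $\tn{W_s}_{p_1}\leq C\tn{V}_q$ whenever $\tn{V}_q\leq1$. In view of \eqref{dom} and \eqref{coercive}, we can fix $\delta>0$ such that, for $\tn{V}_q\leq\delta$ and $s\in[0,1]$,
\begin{equation}\label{rel}
W_{s,x}\in\cB\ \text{ for all }x\quad\Longrightarrow\quad
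\sum_x|\langle\psi,W_{s,x}\psi\rangle|\leq\varepsilon\langle\psi,H\psi\rangle\ \text{ on }\cA\Omega .
\end{equation}

Suppose first that $V$ has finitely many non-zero terms, and identify $V$ and $G_s$ with the bounded sums of their terms. Let $I$ be the set of $s\in[0,1]$ such that, for all $s'\leq s$, the operator $H+s'V$ has a simple lowest eigenvalue $E_{s'}$ with gap at least $\gamma/2$. The two lowest min-max values of $H+sV$ are Lipschitz in $s$, so $I$ is a closed interval containing $0$. On $I$, perturbation theory gives unit eigenvectors $\Omega_s$ with $\Omega_0=\Omega$ and
\[
\partial_s\Omega_s=-(H+sV-E_s)^{-1}\big(1-|\Omega_s\rangle\langle\Omega_s|\big)V\Omega_s=-iG_s\Omega_s .
\]
Here we used $G_s\Omega_s=\hat m(H+sV-E_s)V\Omega_s$. If $\partial_sU_s=-iG_sU_s$ and $U_0=1$, then $\Omega_s=U_s\Omega$ and $\beta_s(A)=U_s^*AU_s$. By the support of $\hat\theta$, the vector $\alpha_\theta^s(A)\Omega_s$ is a multiple of $\Omega_s$ for every $A$. Hence $Y_{s,x}\Omega$ is a multiple of $\Omega$, and $W_{s,x}\in\cB$.

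By \eqref{deriv}, the operator $U_s^*(H+sV-E_s)U_s$ equals $\sum_x(h_x+W_{s,x})$ on its core $\cA\Omega$. By \eqref{rel} it is at least $(1-\varepsilon)H$ there. So the gap is at least $3\gamma/4$ on $I$, and continuity gives $I=[0,1]$. This proves stability.

For a general $V$ with $\tn{V}_q\leq\delta$, apply the above to the truncations $(1_{Q_r}(x)V_x)_x$. By the convergence statement in (L3), used first for $\alpha^s$ and then for $\beta_s$, the corresponding operators $W_{1,x}$ converge in norm to those of $V$ as $r\to\infty$. So the latter belong to $\cB$, and \eqref{rel} gives \eqref{conj} with $W:=W_1$.
\end{proof}

\subsection{Construction of a Tensionless Weight}

We first record the GNS construction. Let $w$ be a positive, continuous functional on $\cB$ which is invariant under $\alpha_t$ and $\tau_x$. Let $\cK$ be the Hilbert space obtained from $\cJ$ with the inner product $\langle[a],[b]\rangle:=w(a^*b)$. The formulas
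\[
\pi_w(A)[b]:=[Ab],\qquad e^{itL}[b]:=[\alpha_t(b)]\qquad(A\in\cA)
\]
define a representation, which extends to $\fA$, and a strongly continuous unitary group implementing $\alpha_t$. Translations are implemented by the unitaries $[b]\mapsto[\tau_xb]$. The vectors $[b]$ form a core for $L$, and $L[b]=[[H,b]]$. Thus $w$ is a ground weight if and only if $L\geq0$. In that case $(\pi_w,L)$ is a positive-energy representation. Note also that
\begin{equation}\label{filter}
[\alpha_g(b)]=\hat g(L)[b].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
\emph{Step 1: Approximate weights.} For each $j\in\mathbb N$ there is a finite $\Lambda_j$ such that
\[
H_j:=H-j^{-1}K_{\Lambda_j}\quad\text{satisfies}\quad E_j:=\inf\operatorname{spec}H_j<0 .
\]
Let $\alpha^{(j)}$ be the dynamics implemented by $H_j$. Its interaction differs from $H$ by $O(1/j)$ in every norm $\tn{\cdot}_q$. Pick $g$ such that $\hat g$ is smooth, $\hat g(E_j)\neq0$, and $\hat g$ has compact support below $\min\{0,E_j+1/j\}$. Then pick $A\in\cA$ with $\hat g(H_j)A\Omega\neq0$. Since $H_j\Omega=0$,
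\[
\psi_j(t):=e^{itH_j}\hat g(H_j)A\Omega=\alpha^{(j)}_t\alpha^{(j)}_g(A)\Omega\in\cA\Omega .
\]
These vectors have negative energy for $H_j$, so
\begin{equation}\label{neg}
0\leq\langle\psi_j(t),H\psi_j(t)\rangle<j^{-1}\sum_x\langle\psi_j(t),k_x\psi_j(t)\rangle .
\end{equation}
By \eqref{finite} and (L2), the last sum grows at most polynomially in $t$. For a family $(X_x)$ in $\cB$ with $\sup_x\|X_x\|_{p_1,x}<\infty$, put
\[
M_j\big((X_x)\big):=c_j\int e^{-|t|/j}\sum_x\langle\psi_j(t),X_x\psi_j(t)\rangle\,dt ,
\]
where $c_j>0$ is fixed by $M_j((k_x))=1$. Applying \eqref{dom} to real and imaginary parts, we get
\begin{equation}\label{uniform}
c_j\int e^{-|t|/j}\sum_x|\langle\psi_j(t),X_x\psi_j(t)\rangle|\,dt\leq C\sup_x\|X_x\|_{p_1,x}
\end{equation}
with $C$ independent of $j$.

The functionals $w_j(X):=M_j((\tau_xX))$ on $\cB$ are positive, translation invariant and uniformly bounded for $\|\cdot\|_{p_1}$. They satisfy $w_j(k)=1$ and, by \eqref{neg}, $0\leq w_j(h)\leq1/j$. Let $w$ be a weak$^*$ cluster point. It is positive, continuous and translation invariant, with $w(k)=1$ and $w(h)=0$.

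\emph{Step 2: Time invariance.} Let $X\in\cB$. Integrating by parts in $t$, for each $x$ separately, and using \eqref{uniform}, we find
\[
\big|M_j\big(([H_j,\tau_xX])\big)\big|\leq Cj^{-1}\|X\|_{p_1}.
\]
The difference $\tau_x([H,X])-[H_j,\tau_xX]=j^{-1}[K_{\Lambda_j},\tau_xX]$ lies in $\cB$. By (L1) it is $O(1/j)$ in $\|\cdot\|_{p_1,x}$, uniformly in $x$. Hence $w([H,X])=0$. As $t\mapsto\alpha_t(X)$ is differentiable in $\cA$, it follows that $w\circ\alpha_t=w$.

\emph{Step 3: Positivity of $L$.} Let $b\in\cJ$ and $\hat g\in C_c^\infty((-\infty,0))$, and set $a:=\alpha_g(b)$. The $H_j$-spectrum of $\psi_j(t)$ lies in $[E_j,E_j+1/j]$. By (L4), for all large $j$,
\[
\alpha_g^{(j)}(\tau_xb)\,\psi_j(t)=0\qquad\text{for all }x\text{ and }t.
\]
Since $H_j\Omega=0$, the operators $D_x:=\tau_xa-\alpha^{(j)}_g(\tau_xb)$ belong to $\cJ$. By (L3), $\sup_x\|D_x\|_{p_1,x}=O(1/j)$. Therefore
\[
w_j(a^*a)=M_j\big((D_x^*D_x)\big)=O(j^{-2}),
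\]
and $w(a^*a)=0$. By \eqref{filter}, $\hat g(L)=0$ for all such $g$. Thus $L\geq0$.
\end{proof}

\section{Technical Proofs in Positive-Energy Sectors}\label{sec:sectors}

\subsection{Absence of Ground Weights under Condition A3}

\begin{lemma}[Multiples of the vacuum]\label{lem:multiple}
Let $\omega$ be a ground state with gap at least $\gamma'$ of an interaction $H'$. Let $(\pi,L)$ be a positive-energy representation of $H'$ which is a multiple of the vacuum representation. Then every unit vector with $L$-spectrum in $[0,\gamma')$ induces the state $\omega$.
\end{lemma}

\begin{proof}
Write $\pi(A)=A\otimes1$ on $\cH\otimes\cK_1$, and denote the GNS Hamiltonian by $H'$ as well. The unitaries $e^{itL}(e^{-itH'}\otimes1)$ commute with $\pi(\fA)$. By irreducibility, $e^{itL}=e^{itH'}\otimes e^{itL_1}$ for a self-adjoint $L_1$. Since $H'\Omega=0$ and $L\geq0$, we have $L_1\geq0$. So the vector lies in $\Omega\otimes\cK_1$.
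\end{proof}

\begin{lemma}[Approximate units with small energy transfer]\label{lem:unit}
For $X=X^*\in\cB$ there are self-adjoint $b_j\in\cB$ such that $e_j:=\alpha_\theta(b_j)$ satisfies $e_jXe_j\to X$ in $\cA$.
\end{lemma}

\begin{proof}
Let $\rho(t):=\sup_{|s|\leq1}\theta(t+s)$ and
\[
Y:=\int\rho(t)\,\alpha_{-t}(X^2)\,dt,\qquad v_j:=e^{-jY},\qquad b_j:=1-v_j .
\]
Then $0\leq Y\in\cB$, $b_j\Omega=0$ and $0\leq e_j\leq1$. Comparing $v_j$ with the local operator $e^{-j\E_{r,0}Y}$ gives
\[
\|v_j-\E_{r,0}v_j\|\leq2\min\{1,\,j\|Y-\E_{r,0}Y\|\}\leq2\big(j\|Y-\E_{r,0}Y\|\big)^{1/16}.
\]
Thus $b_j\in\cB$ and, by (L2), $\|e_j\|_p\leq C_pj^{1/16}$ for every $p$.

For a unit vector $\xi\in\cH$ let $\phi(t):=\|\alpha_{-t}(X)v_j\xi\|^2$. There is a constant $M$, depending only on $X$, such that $\phi\leq M$ and $\phi$ is $M$-Lipschitz. Moreover,
\[
\int\rho(t)\phi(t)\,dt=\langle\xi,Ye^{-2jY}\xi\rangle\leq1/j .
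\]
On the interval $[t,t+\phi(t)/(2M)]$ we have $\phi\geq\phi(t)/2$ and $\rho\geq\theta(t)$. Hence $\theta(t)\phi(t)^2\leq4M/j$. Taking the supremum over $\xi$, we obtain
\[
\|X(1-e_j)\|\leq\int\theta(t)\,\|\alpha_{-t}(X)v_j\|\,dt\leq(4M/j)^{1/4}\int\theta(t)^{3/4}dt .
\]
So $Z_j:=X-e_jXe_j=X(1-e_j)+(1-e_j)Xe_j$ satisfies $\|Z_j\|\leq Cj^{-1/4}$ and $\|Z_j\|_{2p}\leq C_pj^{1/8}$. By \eqref{interp}, $\|Z_j\|_p\leq C_pj^{-1/16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}(i)]
By A3, $\pi_w$ is a multiple of the vacuum representation. Let $X$ and $e_j$ be as in Lemma \ref{lem:unit}. By \eqref{filter}, $[e_j]=\hat\theta(L)[b_j]$ has $L$-spectrum in $[0,\gamma/2]$. Lemma \ref{lem:multiple} gives
\[
w(e_jXe_j)=\langle[e_j],\pi_w(X)[e_j]\rangle=w(e_j^2)\,\omega(X)=0 .
\]
By continuity, $w(X)=0$.
\end{proof}

\subsection{Ground Weights in the Toric Code Phase}

\begin{proof}[Proof of Theorem \ref{thm:liouville}(ii)]
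After conjugating with $\sigma$, we may assume $\omega=\omega_0$. We use the commuting defect projections $n_x$ of Section \ref{sec:toric}. For finite $\Lambda$ define
\[
u_\Lambda:=1-\prod_{x\in\Lambda}(1-n_x)\in\cB,\qquad z_\Lambda:=\prod_{x\notin\Lambda}\big(1-\pi_w(n_x)\big),\qquad\xi_\Lambda:=z_\Lambda[u_\Lambda].
\]
Thus $\xi_\Lambda$ has at least one defect, and all its defects lie in $\Lambda$. Since $\pi_w$ is a direct sum of anyon representations, $z_\Lambda\to1$ strongly as $\Lambda\uparrow\Z^2$.

For $x\in\Lambda$ we have $\pi_w(n_x)\xi_\Lambda=z_\Lambda[n_x]$. Hence, for all $x$,
\begin{equation}\label{density}
\langle\xi_\Lambda,\pi_w(n_x)\xi_\Lambda\rangle\leq w(n_0)1_\Lambda(x).
\end{equation}
By \eqref{refdom}, the local energies $\epsilon_\Lambda(x):=\langle\xi_\Lambda,\pi_w(h_x)\xi_\Lambda\rangle$ obey
\begin{equation}\label{eps}
|\epsilon_\Lambda(x)|\leq C(F*1_\Lambda)(x).
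\end{equation}
Translation invariance gives $\epsilon_\Lambda(x)=\epsilon_{\Lambda-x}(0)$.

We claim that $\epsilon_\Lambda(0)\to w(h)$ as $\Lambda\uparrow\Z^2$. Let $h^{(j)}$ be the local approximations of Lemma \ref{lem:ref}(ii). They satisfy $h^{(j)}=uh^{(j)}u$ with $u:=u_{Q_{2j}}$. For $\Lambda\supset Q_{2j}$,
\begin{equation}\label{ulimit}
\pi_w(u)\xi_\Lambda=z_\Lambda[u]\longrightarrow[u].
\end{equation}
So $\langle\xi_\Lambda,\pi_w(h^{(j)})\xi_\Lambda\rangle\to w(h^{(j)})$. By \eqref{refdom} and \eqref{density}, the contribution of $h-h^{(j)}$ tends to zero as $j\to\infty$, uniformly in $\Lambda$. Since also $w(h^{(j)})\to w(h)$, the claim follows.

The claim applies to all sites deep inside $Q_r$. By \eqref{eps}, the other sites contribute $o(|Q_r|)$. Therefore
\[
\lim_{r\to\infty}|Q_r|^{-1}\sum_x\epsilon_{Q_r}(x)=w(h).
\]
On the other hand, Lemma \ref{lem:double} with $D=h$ and $\mu=\gamma$ gives $\sum_x\epsilon_\Lambda(x)\geq\frac\gamma2\|\xi_\Lambda\|^2$.

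If $\Lambda_i$ are disjoint subsets of $\Lambda$, the projections $z_{\Lambda_i}\pi_w(u_{\Lambda_i})$ are mutually orthogonal and map $\xi_\Lambda$ to $\xi_{\Lambda_i}$. Thus $\|\xi_\Lambda\|^2\geq\sum_i\|\xi_{\Lambda_i}\|^2$. Filling $Q_r$ with translates of a fixed cube $Q_R$, we conclude that
\[
w(h)\geq\frac\gamma2\,\frac{\|\xi_{Q_R}\|^2}{|Q_R|}\qquad\text{for every }R.
\]
If $w(h)=0$, all $\xi_{Q_R}$ vanish. By \eqref{ulimit}, $[u_{Q_{2j}}]=0$ for all $j$. So $w(X^{(j)})=0$ for every self-adjoint $X\in\cB$, and $w=0$ by continuity.
\end{proof}

\subsection{Cutting Out Defects}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
We treat both parts together. In part (ii) put $h'_x:=h_x$ and omit the second spin system. Let $(\pi,L)$ be a positive-energy representation. Let $\xi$ be a unit vector with $L$-spectrum in $[0,E]$, let $\varphi$ be its state, and put $\kappa(x):=\varphi(k_x)$. The main task is to show that $\sum_x\kappa(x)<\infty$.

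We pass to the reference model of Section \ref{sec:ref} by setting
\[
\tilde\varphi:=(\varphi\otimes\omega')\circ\sigma,\qquad\tilde h_x:=\sigma^{-1}(h'_x\otimes1),\qquad\tilde k_x:=\sigma^{-1}(k_x\otimes1).
\]
The families $(\tilde h_x)$ and $(\tilde k_x)$ are interactions whose terms annihilate the GNS vector of $\omega_0$. The operators $k_x':=(\mathrm{id}\otimes\omega')(\sigma(n_x))$ form an interaction with terms in $\cB$. Hence \eqref{dom} gives
\begin{equation}\label{nu}
\nu(x):=\tilde\varphi(n_x)=\varphi(k'_x)\leq C(F*\kappa)(x).
\end{equation}

\emph{Step 1: Splitting the state.} Let $\Lambda=Q_r$. There are states $\pin$ and $\pout$ with the following properties.
\begin{itemize}
\item $\pin$ agrees with $\tilde\varphi$ in $Q_{r-1}$, and $\pin(n_x)=1_\Lambda(x)\nu(x)$.
\item $\pout=\sum_i\tilde\varphi(T_i^*\,\cdot\,T_i)$ for finitely many $T_i$ supported in $Q_{r+1}$ with $\sum_iT_i^*T_i=1$, and $\pout(n_x)\leq1_{\Lambda^c}(x)\nu(x)+\delta_{x,0}$.
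\end{itemize}
For a product state $\omega_0$, reset the spins outside $\Lambda$, respectively inside $\Lambda$, to $\omega_0$. For the toric code, $\pout$ is obtained by measuring the stars and plaquettes labelled by $\Lambda$ and moving all defects found to the origin along strings. To obtain $\pin$, measure those labelled by $Q_{r'}\setminus\Lambda$, move the defects found out of $Q_{r'}$ along strings that avoid $Q_{r-1}$, and take a weak$^*$ cluster point as $r'\to\infty$.

\emph{Step 2: Two energy inequalities.} Let $\Xi:=\xi\otimes\Omega'$, where $\Omega'$ is the GNS vector of $\omega'$. Let $\tilde T_i$ be the operator representing $\sigma(T_i)$. As $\sigma(T_i)$ is almost local, $\tilde T_i$ preserves the domain of $L\otimes1$, and
\begin{equation}\label{release}
\sum_x\big(\tilde\varphi(\tilde h_x)-\pout(\tilde h_x)\big)=\langle\Xi,(L\otimes1)\Xi\rangle-\sum_i\langle\tilde T_i\Xi,(L\otimes1)\tilde T_i\Xi\rangle\leq E .
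\end{equation}
We also have
\begin{equation}\label{inside}
\sum_x\pin(\tilde h_x)\geq c\sum_x\pin(\tilde k_x).
\end{equation}
In part (i), $\pin$ is a finite mixture of states $\omega_0(A^*\,\cdot\,A)$ with $A$ local. These correspond to the vectors $\sigma(A)(\Omega\otimes\Omega')$. The GNS Hamiltonian of $H'$ dominates every $cK_{\Lambda'}$ with $\Lambda'$ finite, also after tensoring with the identity, and \eqref{inside} follows. In part (ii), apply Lemma \ref{lem:double} with $D=\tilde h_0-c\tilde k_0$ and $\mu=0$.

\emph{Step 3: Boundary terms.} Put $\ell:=d+3$, $d_x:=\big||x|-r\big|$ and
\[
\eta_r(x):=(1+d_x)^{-\ell}(F*\kappa)(x).
\]
Let $X_x$ be $\tilde h_x$ or $\tilde k_x$. We claim that, with $C$ independent of $r$ and $x$,
\begin{align*}
|\tilde\varphi(X_x)-\pin(X_x)|+|\pout(X_x)|&\leq C\eta_r(x)+CF(x)&&(x\in\Lambda),\\
|\tilde\varphi(X_x)-\pout(X_x)|+|\pin(X_x)|&\leq C\eta_r(x)+CF(x)&&(x\notin\Lambda).
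\end{align*}
For the second term in each line, use \eqref{refdom} with exponent $\ell+d+1$. Apart from one at the origin, the defects of the state in question lie at distance at least $d_x$ from $x$. For the first term, the two states agree on the local approximation $X_x^{(j)}$ with $j=\lfloor d_x/3\rfloor$, once $d_x$ exceeds a fixed constant. By Lemma \ref{lem:ref},
\[
\pm\big(X_x-X_x^{(j)}\big)\leq C(1+j)^{-\ell}\sum_yF(x-y)n_y .
\]
For bounded $d_x$, use \eqref{refdom} directly. In all cases we conclude with \eqref{nu} and $F*F\leq CF$.

Combining the claim with \eqref{inside} and \eqref{release}, we arrive at
\begin{equation}\label{caccio}
c\sum_{|x|\leq r}\kappa(x)\leq E+C+C\sum_x\eta_r(x).
\end{equation}

\emph{Step 4: Averaging over the radius.} For $R\geq1$ let $f(r):=(1+r/R)^{-d-1}$, and write $f(x):=f(|x|)$. Uniformly in $R$,
\[
f(r)-f(r+1)\leq\frac{d+1}Rf(r),\qquad f(r)\leq(1+|r-r'|)^{d+1}f(r'),\qquad F*f\leq Cf .
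\]
For the last bound, split $\sum_yF(x-y)f(y)$ at $|y|=|x|/2$. On the outer part $f(y)\leq2^{d+1}f(x)$. The inner part is at most $CF(x)\min\{R,1+|x|\}^d\leq Cf(x)$.

Multiply \eqref{caccio} by $f(r)-f(r+1)$ and sum over $r\geq0$. The three bounds give
\[
c\sum_xf(x)\kappa(x)\leq E+C+\frac CR\sum_xf(x)\kappa(x).
\]
The sum is finite because $\kappa$ is bounded. For large $R$ the last term can be absorbed on the left. Letting $R\to\infty$, we obtain $\sum_x\kappa(x)<\infty$.

\emph{Step 5: Conclusion.} By \eqref{nu}, $\sum_x\nu(x)<\infty$. Let $z_\Lambda$ be the projection onto the joint kernel of the operators representing $\sigma(n_x)$, $x\notin\Lambda$. Then
\[
\|\Xi-z_\Lambda\Xi\|^2\leq\sum_{x\notin\Lambda}\nu(x)\longrightarrow0\qquad(\Lambda\uparrow\Z^d).
\]
The vectors $\xi$ of bounded energy are dense. In part (ii) this shows $z_\Lambda\to1$ strongly, which is the assertion, by Section \ref{sec:toric}. In part (i), the normalized vector $z_\Lambda\Xi$ induces in the reference model a state that equals the pure product state $\omega_0$ outside $\Lambda$. Such a state is normal with respect to $\omega_0$, and so is the norm limit $\tilde\varphi$. Hence $\varphi$ is normal with respect to $\omega$. As the vacuum representation is irreducible, $\pi$ is a multiple of it.
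\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Locality Estimates}\label{sec:locality}

The quantity $\|A-\E_{r,x}A\|$ is at most twice the distance from $A$ to the observables in $Q_r(x)$. This gives
\begin{equation}\label{interp}
\|AB\|_{p,x}\leq C\|A\|_{p,x}\|B\|_{p,x},\qquad\|A\|_{p,x}^2\leq C\|A\|\,\|A\|_{2p,x}.
\end{equation}
For $A,B\geq0$ one has $\|A^{1/2}-B^{1/2}\|\leq\|A-B\|^{1/2}$. Hence $\|A^{1/2}\|_{p,x}^2\leq C\|A\|_{2p,x}$. Applying this twice, we get for self-adjoint $X$
\begin{equation}\label{root}
\big\||X|^{1/2}\big\|_{p,x}^2\leq C\|X\|_{4p,x}.
\end{equation}
We take the next two facts from \cite[Section 2]{BTW}. They are written there for fermions and hold equally for spins, see also \cite{KS}. The interaction norms of \cite{BTW} define the same topology as ours after each $V_x$ is expanded into the telescopic series of its local approximations.
\begin{itemize}
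\item[(L1)] $\|[A,B]\|_{p,x}\leq C_{p,\ell}(1+|x-y|)^{-\ell}\|A\|_{p+\ell,y}\|B\|_{p+\ell,x}$.
\item[(L2)] Let $V(t)$ be a bounded family in $\cV$ with terms norm continuous in $t$. It generates a unique cocycle of automorphisms with $\partial_t\alpha_{s,t}(A)=\alpha_{s,t}(i[V(t),A])$ on $\cA$. For each $p$ there is $q$ such that
\[
\|\alpha_{s,t}(A)\|_{p,x}\leq C(1+|t-s|)^a\|A\|_{p,x},
\]
where $C$ and $a$ depend only on $p$, $d$ and a bound on $\sup_t\tn{V(t)}_q$.
\end{itemize}
For two such families, Duhamel's formula reads
\[
\alpha_{0,t}(A)-\alpha'_{0,t}(A)=\int_0^t\alpha_{0,s}\big(i[V(s)-V'(s),\alpha'_{s,t}(A)]\big)\,ds .
\]
Together with (L1)--(L2) and dominated convergence, it gives the following.
\begin{itemize}
\item[(L3)] For each $p$ there is $q$ such that
\[
\|\alpha_{0,t}(A)-\alpha'_{0,t}(A)\|_{p,x}\leq C(1+|t|)^a\|A\|_{q,x}\sup_s\tn{V(s)-V'(s)}_q ,
\]
with $C$ and $a$ depending only on $p$, $d$ and a bound on the $q$-norms of both families. If a bounded sequence of families converges in norm for each site and time, then the cocycles converge pointwise in norm.
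\end{itemize}
Finally we use the energy transfer relation, see for instance \cite[Section 3]{BDN}.
\begin{itemize}
\item[(L4)] Let $L$ be self-adjoint, $A$ bounded and $\hat g\in C_c^\infty(\mathbb R)$. Then the operator $\int g(t)e^{itL}Ae^{-itL}dt$ maps vectors with $L$-spectrum in a compact set $\Delta$ to vectors with $L$-spectrum in $\Delta+\operatorname{supp}\hat g$.
\end{itemize}

\subsection{Reference Models and Condition A2}\label{sec:ref}

Let $(n_x)$ be a finite-range interaction with $n_x\geq0$, and let $\omega_0$ be a state with $\omega_0(n_x)=0$ for all $x$. Let $\Pi_{r,y}$ be the projection onto the kernel of $\sum_{x\in Q_r(y)}n_x$. Polynomial local gaps and local topological order mean here that, for some $a\geq0$ and uniformly in $y$,
\begin{gather}
1-\Pi_{r,y}\leq C(1+r)^a\sum_{x\in Q_r(y)}n_x,\label{LG}\\
\|\Pi_{2r,y}A\Pi_{2r,y}-\omega_0(A)\Pi_{2r,y}\|\leq C_\ell(1+r)^{-\ell}\|A\|\label{LTQO}
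\end{gather}
for all $\ell$ and all $A$ supported in $Q_r(y)$. Both hold for a pure product state, with $1-n_x$ the rank-one projection onto its vector at $x$. They also hold for the toric code.

\begin{lemma}[Annihilators in a reference model]\label{lem:ref}
Assume \eqref{LG}--\eqref{LTQO}.
\begin{itemize}
\item[(i)] For each $\ell$ there are $p$ and $C$ such that, for all $y$ and all $b,X\in\cA$ with $X=X^*$ and $\omega_0(b^*b)=\omega_0(X^2)=0$,
\begin{equation}\label{refdom}
b^*b\leq C\|b\|_{p,y}^2\sum_x\frac{n_x}{(1+|x-y|)^{\ell}},\qquad\pm X\leq C\|X\|_{p,y}\sum_x\frac{n_x}{(1+|x-y|)^{\ell}} .
\end{equation}
\item[(ii)] For such $X$, the local operators
\[
X^{(j)}:=(1-\Pi_{2j,y})(\E_{j,y}X)(1-\Pi_{2j,y})
\]
annihilate the GNS vector of $\omega_0$. For all $p$ and $\ell$ there is $q$ such that $\|X-X^{(j)}\|_{p,y}\leq C(1+j)^{-\ell}\|X\|_{q,y}$.
\end{itemize}
\end{lemma}

\begin{proof}
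We take $y=0$, drop it from the notation and put $\Pi_{-1}:=1$. Applying \eqref{LTQO} to $\E_r(b^*b)$, and using that $\Pi_r$ decreases with $r$, we get for every $p$
\begin{equation}\label{small}
\|b\Pi_{r-1}\|^2\leq C_p(1+r)^{-p}\|b\|_p^2,\qquad r\geq0.
\end{equation}
Hence $b=\sum_{r\geq0}b\Pi_{r-1}(1-\Pi_r)$ in norm. By the Cauchy--Schwarz inequality and \eqref{LG},
\[
b^*b\leq C\sum_r(1+r)^2\|b\Pi_{r-1}\|^2(1-\Pi_r)\leq C\|b\|_p^2\sum_r(1+r)^{2+a-p}\sum_{|x|\leq r}n_x .
\]
For large $p$ this is the first bound in \eqref{refdom}. The second follows from it and \eqref{root}.

For (ii), note that $\|X-X^{(j)}\|\leq\|X-\E_jX\|+2\|X\Pi_{2j}\|$. By \eqref{small}, this decays faster than any power of $j$. That controls the terms in the supremum defining $\|X-X^{(j)}\|_p$ up to the radius $2j+O(1)$ of the support of $X^{(j)}$. For larger radii, the terms equal those of $X$ itself.
\end{proof}

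\begin{proof}[Proof of Proposition \ref{prop:A2}]
For a translation-invariant reference model, Lemma \ref{lem:ref} gives A2 with $k=Cn_0$. In the toric code phase take $k=C\sigma(n_0)$ and use (L2).

Let $\omega$ be invertible. The operators $k'_x:=(\mathrm{id}\otimes\omega')(\sigma(n_x))$ are positive, lie in $\cB$ by \eqref{inv}, and form an interaction. For $b\in\cJ$, apply \eqref{refdom} with $\ell=d+2$ to $\sigma^{-1}(b\otimes1)$, and then apply the positive map $(\mathrm{id}\otimes\omega')\circ\sigma$. This gives
\begin{equation}\label{nonTI}
b^*b\leq C\|b\|_p^2\sum_x(1+|x|)^{-1}F(x)k_x' .
\end{equation}
It remains to replace the $k'_x$ by translates of a single operator.

The set $\mathcal S:=\{\tau_{-x}(k'_x)^{1/2}:x\in\Z^d\}\subset\cJ$ is bounded in $\cA$. Given $\delta>0$, \eqref{nonTI} shows that for large $R$ the operator $k'':=\sum_{|x|\leq R}k_x'$ satisfies
\[
b^*b\leq Ck''+\delta\sum_xF(x)k'_x\qquad\text{for all }b\in\mathcal S .
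\]
Fix a state $\varphi$ and consider the bounded functions
\[
\chi(y):=\sup_{b\in\mathcal S}\varphi(\tau_y(b^*b)),\qquad\kappa(y):=\varphi(\tau_yk'').
\]
Since $\varphi(\tau_yk'_x)\leq\chi(x+y)$, we get $\chi\leq C\kappa+\delta F*\chi$. Let $C_F$ satisfy $\sum_xF(x)\leq C_F$ and $F*F\leq C_FF$, and take $\delta=1/(2C_F)$. Iteration gives $\chi\leq CF*\kappa$. Inserting this into \eqref{nonTI}, we find
\[
\varphi(b^*b)\leq C\|b\|_p^2\sum_xF(x)\varphi(\tau_xk''),\qquad b\in\cJ,
\]
with $C$ independent of $\varphi$. This is A2 with $k=Ck''$.
\end{proof}

\subsection{The Toric Code}\label{sec:toric}

Place the two qubits at $x\in\Z^2$ on the two edges leaving $x$ in the positive directions. Let $S_x$ be the star operator at $x$ and $P_x$ the plaquette operator with lower left corner $x$. These \emph{stabilizers} are commuting Pauli products supported in $Q_1(x)$. Set
\[
n_x:=1-\tfrac14(1+S_x)(1+P_x).
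\]
We use two standard facts \cite{K03}.
\begin{itemize}
\item[(T1)] A finite Pauli product anticommutes with an even number of stars and an even number of plaquettes. A string along a path, respectively a dual path, anticommutes exactly with the two stars, respectively plaquettes, at its ends.
\item[(T2)] A Pauli product supported in $Q_r(y)$ that commutes with all stabilizers is, up to a phase, a product of stabilizers labelled by $Q_{r+1}(y)$.
\end{itemize}
The $n_x$ are commuting projections, which gives \eqref{LG}, and (T2) gives \eqref{LTQO}.

A \emph{syndrome} is a finite set $s$ of stabilizers. There is a state $\omega_s$ in which exactly these take the value $-1$ and all others the value $1$, obtained from $\omega_0$ by strings running to infinity. By (T2) it is unique, hence pure. By (T1), $\omega_s$ and $\omega_{s'}$ are equivalent if and only if $s$ and $s'$ have the same parity of stars and the same parity of plaquettes. The four resulting classes are the anyon representations.

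A representation $\pi$ is a direct sum of these if and only if $\prod_{x\notin\Lambda}(1-\pi(n_x))\to1$ strongly as $\Lambda\uparrow\Z^2$. Indeed, this says that vectors with a definite syndrome span a dense subspace.

\begin{lemma}[Energy bounds in the anyon sectors]\label{lem:double}
Let $\omega=\omega_0$, $\mu\geq0$ and $D=D^*\in\cB$. Suppose that
\[
\sum_x\langle\psi,\tau_x(D)\psi\rangle\geq\mu\big(\|\psi\|^2-|\langle\Omega,\psi\rangle|^2\big),\qquad\psi\in\cA\Omega .
\]
Let $\varphi$ be a state with $\varphi(n_x)=0$ outside a finite set $\Lambda$, and let $u_\Lambda:=1-\prod_{x\in\Lambda}(1-n_x)$. Then
\[
\sum_x\varphi(\tau_xD)\geq\frac\mu2\,\varphi(u_\Lambda).
\]
\end{lemma}

\begin{proof}
The states in question form a weak$^*$ compact face of the state space. By \eqref{refdom}, the series converges uniformly on it. By the Krein--Milman theorem we may take $\varphi$ pure.

Decompose the GNS vector $\xi$ of $\varphi$ according to the values of the stabilizers labelled by $\Lambda$. Let $\xi_0$ be one non-zero component, normalized, and let $s$ be its syndrome. By irreducibility, the vectors obtained from $\xi_0$ by Pauli products span a dense subspace. Each has a definite syndrome, and by (T2) two of them with the same syndrome are proportional. Hence every component of $\xi$ is a multiple of one of them. Thus
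\[
\varphi=\omega_s(A^*\,\cdot\,A),
\]
where $A$ is a finite linear combination of Pauli products that commute with all stabilizers labelled outside $\Lambda$.

For large $y\in\Z^2$, the union of $s$ and its translate by $y$ has even parities. By (T1) it is the syndrome of $R_y\Omega$ for a finite Pauli product $R_y$. Put
\[
\psi_y:=A\,\tau_y(A)\,R_y\Omega .
\]
All defects of $\psi_y$ lie in $\Lambda\cup(\Lambda+y)$. For local $X,X'$ and large $y$,
\[
\langle R_y\Omega,X\tau_y(X')R_y\Omega\rangle=\omega_s(X)\,\omega_s(X').
\]
Indeed, for Pauli products both sides vanish unless $X$ and $X'$ commute with all stabilizers, and in that case (T2) applies. Hence $\psi_y$ is a unit vector for large $y$, and its state converges to $\varphi$ both near $0$ and, after translation, near $y$.

By \eqref{refdom}, the sites far from both $0$ and $y$ contribute uniformly little to $\sum_x\langle\psi_y,\tau_x(D)\psi_y\rangle$. This sum therefore tends to $2\sum_x\varphi(\tau_xD)$ as $|y|\to\infty$. Finally,
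\[
1-|\langle\Omega,\psi_y\rangle|^2\geq\langle\psi_y,u_\Lambda\psi_y\rangle=\varphi(u_\Lambda)
\]
for large $y$. The hypothesis, applied to $\psi_y$, gives the assertion.
\end{proof}

\end{document}
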